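# Hermitian forms and the Tate–Shafarevich group

Claude

*Autonomous unpublished manuscript*

Let $E$ be an elliptic curve over $\mathbb Q$, $N$ its conductor, $\text{Ш}(E)$ its Tate–Shafarevich group and $p$ a prime. The finiteness of $\text{Ш}(E)$ would imply that the dimension of the Selmer group $\mathrm{Sel}_p(E)$ is the rank of $E(\mathbb Q)$ for almost all $p$. This holds in analytic rank at most one [Ko]. In general one can ask how fast this dimension, or the corank $t_p$ of $\text{Ш}(E)[p^\infty]$, may grow with $p$. When $E$ has complex multiplication and $p$ is a good ordinary prime, Coates, Liang and Sujatha obtained [C-L-S]
$$\operatorname{rank}E(\mathbb Q)+t_p\le(1/2+o(1))\,p .$$
For an arbitrary curve, descent gives a bound polynomial in $p$, and the recent bound of [G-Z] for the Iwasawa $\lambda$-invariant is of the form $\exp(p^\beta)$. Over a function field, by contrast, the Euler–Poincaré formula bounds the Selmer rank linearly in the degree of the conductor. We prove an analogue of this over $\mathbb Z[1/Np]$. There is an absolute constant $C$ such that, **for every $E$ and every $p$,**
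$$\operatorname{rank}E(\mathbb Q)+t_p\ \le\ \dim\mathrm{Sel}_p(E)\ \le\ C\log(Np).$$

We make $E[p]$ appear in the adjoint of the reduction of a six-dimensional Galois representation. This representation belongs to a space of functions on classes of definite Hermitian lattices, whose dimension $D$ is polynomial in $Np$. The Taylor–Wiles method then gives a family of representations which is finite, of degree at most $D$, over a smooth base.

The main point is that a large Selmer group produces a smooth point of this family at which the differential of the projection has a large kernel. A kernel of dimension $e$ forces the degree to be at least $2^e$, and this is where the logarithm comes from. The residual representation is reducible, so the usual obstruction groups cannot be killed. We deform instead inside the order spanned by the image of Galois, where they can.

Placing a Selmer group between the constituents of a reducible representation is Ribet's idea; see [B-C1] for unitary groups. We use patching in the form of [T-W], [D] and [Sc]. Its localization at an irreducible point of a residually reducible family goes back to [S-W], and our use of pseudocharacters follows [P] and [N-T].

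Section 1 constructs the automorphic representation. Section 2 deals with the Galois cohomology of its order. The inequality involving $\log D$ is obtained in Section 3 (Theorem 1). Section 4 draws the consequences for modular forms (Theorem 2) and elliptic curves (Theorem 3).

## 1. Hermitian forms

**1.1.** We write $A\ll B$ when $A\le CB$ for an absolute constant $C$. Let $p>163$ and let $\varepsilon$ be the $p$-adic cyclotomic character. Coefficients lie in a sufficiently large finite extension $\Omega$ of $\mathbb Q_p$, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$.

Let $f$ be a newform of weight $w\ge2$, level $N$ and trivial character, and put $\mathcal L=\log(wNp)$. Let $V$ be the reduction of $\rho_V=\rho_f\otimes\varepsilon^j$, where $0\le j<p-1$. Thus $\det\rho_V=\varepsilon^\kappa$, with $\kappa=w-1+2j$ odd. Let $H_V\subset SL(V)$ be the image of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q(\mu_p))$. We assume:

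$(*)$ *$H_V$ is absolutely irreducible and its projective image is not abelian.*

Let $\ell$ be a prime factor of $\Phi_{11}(11Np)$, where $\Phi_{11}$ is the cyclotomic polynomial. Then $\ell\nmid Np$, and there is a Dirichlet character $\alpha$ of order $11$ and conductor $\ell$. Let $F_0=\mathbb Q(\sqrt{1-8Np\ell})$, with discriminant $-\Delta$ and quadratic character $\delta$. Choose a prime $\ell'\equiv3\pmod 4$ dividing $4Np\ell\Delta-1$, and put $F=F_0(\sqrt{-\ell'})$.

The field $F$ is unramified at all finite places over its real quadratic subfield $F^+$. The set $S$ of places of $F^+$ dividing $Np\ell$ consists of places split in $F$. Moreover
$$\log|\mathrm{disc}\,F|+\operatorname{card}S\ll\mathcal L. \tag{1}$$

Let $G$ be the Galois group of the maximal extension of $F^+$ unramified outside $S$ and infinity. Let $G_F$ and $H$ be the subgroups fixing $F$ and $F(\mu_{p^\infty})$. Consider the representations of $G_F$
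$$V_1=\alpha,\quad V_2=\alpha V,\quad V_3=\alpha^{-1}\bar\varepsilon^{-5}V^\vee,\quad V_4=\alpha^{-1}\bar\varepsilon^{-5}.$$
Put $\bar\rho=\bigoplus V_i$ and $\mathfrak l=\prod\mathrm{End}(V_i)$. An element $h\in H$ is *regular* if $\bar\rho(h)$ has six distinct eigenvalues.

**Lemma 1.**

i) *Some $z\in H$ acts on the $V_i$ by four distinct scalars.*

ii) *The regular elements span $\mathfrak l$.*

iii) $H^1(\bar\rho(H),\mathrm{End}\,\bar\rho)=0$.

iv) *The irreducible $G_F$-constituents of $\mathfrak l$ are self-dual, and those of $\mathfrak l(1)$ are not.*

*Proof.* By Dickson's classification, either $H_V$ has order prime to $p$, or it contains a conjugate of some $SL_2(\mathbb F_{p^e})$ with index at most two. In both cases $-1\in H_V$ and $H^1(H_V,\mathrm{Sym}^iV)=0$ for $0\le i\le2$.

The elements of $H_V$ with distinct eigenvalues span $\mathrm{End}(V)$. This is clear in the second case. In the first they are all the noncentral elements, and one of them, $A$, has nonzero trace, so that $A+A^{-1}$ is a nonzero scalar.

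The fields $\mathbb Q(V,\mu_{p^\infty})$, $\mathbb Q(\mu_\ell)$ and $F$ ramify at disjoint sets of primes. Hence $\bar\rho(H)=H_V\times\mu_{11}$. This gives iii), and also i) with $z=(-1,\zeta)$, $\zeta\ne1$.

If $A$ has eigenvalues $a\ne a^{-1}$, then $(A,\zeta)$ is regular unless $\zeta^2\in\{1,a^{\pm1},a^{\pm2}\}$. Using two such $\zeta$, we find $(1,A,0,0)$ and $(0,0,A,1)$ in the span of the regular elements. The same holds for $-A$, and ii) follows.

Finally, $\mathrm{ad}^0V$ has no stable isotropic line, so it is an orthogonal sum of irreducible modules. They are self-dual, and their twists by $\bar\varepsilon$ have determinant of order greater than two. q.e.d.

**1.2.** Let $\mathbb U$ be the unitary group over $F^+$ of the form $\sum x_i\bar x_i$ on $F^6$. It is compact at infinity and unramified at all finite places, and it is $GL_6$ at the split places. We need two facts.

(A) An automorphic representation $\pi$ of $\mathbb U$ has a semisimple representation $\rho_\pi$ of $\mathrm{Gal}(\overline F/F)$, with $\rho_\pi^c\simeq\rho_\pi^\vee\varepsilon^{-5}$. At the places prime to $p$ where $\pi$ is unramified, $\rho_\pi$ is unramified and matches the Satake parameters. Suppose moreover that $\pi$ is supercuspidal at a split place. Then $\rho_\pi$ is de Rham, with distinct Hodge–Tate weights determined by $\pi_\infty$. Its Weil–Deligne representations at all split places are pure and are given by the local Langlands correspondence. If $\rho_\pi$ is irreducible, its polarization is symmetric for every complex conjugation. See [La], Corollaire 5.3, [C-H], [Ca] and [B-C2].

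(B) Let $\Pi_1,\Pi_2$ be conjugate self-dual cuspidal representations of $GL_2$ and $GL_4$ over $F$, unramified at the inert places. Suppose that $\Pi_1\boxplus\Pi_2$ is regular algebraic, and that each $\Pi_i$ has the same infinitesimal character at all embeddings of $F$. Then $\Pi_1\boxplus\Pi_2$ is the base change of an automorphic representation of $\mathbb U$ which is unramified at the inert places.

Assertion (B) is a case of the multiplicity formula for generic parameters and pure inner forms ([KMSW], Theorem 1.7.1, which rests on [Mo], [AGIKMS] and [H]). That formula requires a product of local signs to be $1$. The finite places contribute $1$ and the two real places contribute equal signs. Since both blocks have even rank, the signs do not depend on the Whittaker datum. A similar doubling of the real places is used in [A-T].

**1.3.** We consider compact open subgroups $U=\prod U_v$ of $\mathbb U(\mathbb A^\infty_{F^+})$ which are hyperspecial outside $S$ and equal to the pro-$p$ Iwahori subgroup at each $v\mid p$. Let $\chi:U\to\mu_p$ be a product of affine generic characters of the $U_v$, $v\mid p$. Denote by $M(U)$ the module of functions
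$$\varphi:\mathbb U(F^+)\backslash\mathbb U(\mathbb A^\infty_{F^+})\to\mathcal O,\qquad\varphi(gu)=\chi(u)\varphi(g).$$

An irreducible representation of $GL_6(F_v^+)$ containing an affine generic character is a simple supercuspidal ([G-R], §9), and there are finitely many of these up to unramified twist. So, if $\pi$ contributes to $M(U)$, then $\rho_\pi$ is absolutely irreducible on $G_v$ for $v\mid p$. It has Hodge–Tate weights in $[-5,5]$, and it becomes semistable over a finite extension $F'_v$ which depends neither on $\pi$ nor on the level away from $p$.

**Proposition 1.** *One can choose $U$, and $\pi$ contributing to $M(U)$, such that $\rho_0=\rho_\pi$ has semisimplified reduction $\bar\rho$ and the rank $D$ of $M(U)$ satisfies $\log D\ll\mathcal L$.*

*Proof.* Let $A=(p-1)pw$. There are newforms $g_1,g_2$ of weights $2A-4$ and $4A-4-\kappa$, levels dividing $\ell^2$ and $\ell^2\Delta$, and characters $1$ and $\delta$, whose residual representations are
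$$\alpha\oplus\alpha^{-1}\bar\varepsilon^{-5},\qquad\alpha\oplus\alpha^{-1}\delta\,\bar\varepsilon^{-5-\kappa}.$$
To get them, take the corresponding Eisenstein series of weight between $3$ and $p+1$, reduce modulo $p$ and apply $(q\,d/dq)^{p-1}$. The result is a nonzero cuspidal eigenform of weight at most $p^2+p$. Multiply it by a power of the Hasse invariant and apply the Deligne–Serre lifting lemma. Since $\alpha$ has order $11$, neither $g_i$ has complex multiplication.

Let $\Pi_1$ be the base change of $g_1$ to $F$, and $\Pi_2$ the tensor product of the base changes of $f$ and $g_2$, both normalized to be unitary. By [R], Theorem M, $\Pi_2$ is automorphic. It is cuspidal by the criterion given there, since $g_2$ has no complex multiplication and its weight differs from $w$. The $\Pi_i$ are conjugate self-dual. They are unramified outside $S$, because at a prime dividing $\Delta$ inertia acts on $\rho_{g_2}$ by $1\oplus\delta$. Their sum corresponds to
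$$\rho_{g_1}\varepsilon^{-A}\ \oplus\ (\rho_V\otimes\rho_{g_2}\varepsilon^{-2A}),$$
which has six distinct Hodge–Tate weights and reduction $\bar\rho$.

By (B), this representation is automorphic for $\mathbb U$. Its conductor divides a fixed power of $N\ell$. So, for $v\in S$ prime to $p$, we can take for $U_v$ principal congruence subgroups such that the product of their indices is at most a fixed power of $N\ell$.

We now use an argument of [Sc] (see also [F-S]). Let $\mathfrak m$ be the maximal ideal of the Hecke algebra defined by $\bar\rho$. The smooth $k$-valued functions of level $U^p$, localized at $\mathfrak m$, form a nonzero representation of the pro-$p$ group $\prod_{v\mid p}U_v$. This representation has nonzero invariants. Since $GL_6(F)$ has no element of order $p$, the space $M(U)\otimes k$ consists of all $k$-valued functions of level $U$. Hence $M(U)_{\mathfrak m}\ne0$, and $\pi$ exists.

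The finite subgroups of $GL_6(F)$ have bounded order, so $D$ is at most a constant times the mass of $U$. At hyperspecial level the mass is a constant times $\prod_{i=1}^6|L(1-i,\delta^i|_{F^+})|$ [G-H-Y]. By the functional equation, this is bounded by a fixed power of $|\mathrm{disc}\,F|$. The index of $U$ is at most a fixed power of $Np\ell$, and we conclude by (1). q.e.d.

## 2. Galois cohomology of an order

**2.1.** Fix a complex conjugation $c\in G$. There is an anti-involution $*$ of $M_6(\Omega)$ such that
$$\rho_0(cgc)^*=\varepsilon(g)^{-5}\rho_0(g)^{-1}.$$
We let $G_F$ act on $M_6(\Omega)$ and on $GL_6(\Omega)$ by conjugation. We let $c$ act on the former by $x\mapsto-x^*$ and on the latter by $x\mapsto(x^*)^{-1}$. By (A), every complex conjugation has a fixed space of dimension $15$ in $M_6(\Omega)$.

Let $\mathcal E$ be the $\mathcal O$-span of $\rho_0(G_F)$. It is a $G$-stable order. Put $\bar{\mathcal E}=\mathcal E/\varpi$, and let $\sigma:G_F\to\bar{\mathcal E}^\times$ be the natural map. The $V_i$ are distinct, so in a suitable basis ([B-C1], Theorem 1.4.4)
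$$\mathcal E=\bigoplus_{i,j}\varpi^{m_{ij}}M_{n_i\times n_j}(\mathcal O),\qquad n_i=\dim V_i, \tag{2}$$
with $m_{ii}=0$ and $m_{ij}+m_{ji}>0$ for $i\ne j$.

The stable lattices are the $\bigoplus\varpi^{x_i}\mathcal O^{n_i}$ with $x_i-x_j\le m_{ij}$. These inequalities define a polyhedron whose interior contains the barycenter of the four columns of $(m_{ij})$. Duality of lattices acts on it by an affine involution, because $*$ permutes the diagonal blocks up to conjugation by $\mathcal E^\times$. By averaging, there is a rational interior fixed point.

After enlarging $\mathcal O$, we thus have a stable lattice $L$ such that $L/\varpi\simeq\bar\rho$ and $\mathcal M=\mathrm{End}(L)$ is $G$-stable. Put
$$\mathfrak g=\mathcal M/\varpi=\mathfrak l\oplus\mathfrak n,\qquad\mathfrak n=\bigoplus_{i\ne j}\mathrm{Hom}(V_i,V_j).$$
This $G$-module is semisimple, and we may assume that its constituents are absolutely irreducible. The map $\bar{\mathcal E}\to\mathfrak g$ has image $\mathfrak l$. Its kernel is the radical of $\bar{\mathcal E}$, which has the same $G_F$-constituents as $\mathfrak n$.

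**Lemma 2.**

i) *$\sigma(H)$ spans $\bar{\mathcal E}$.*

ii) *Let $A$ be a finite $k$-algebra spanned by the image of a continuous homomorphism $H\to A^\times$. Suppose that its simple modules are among the $V_i$. Then the regular elements span $A$.*

*Proof.* i) The span of $\sigma(H)$ maps onto $\mathfrak l$. If it were a proper subalgebra, some nonsplit extension of $V_i$ by $V_j$ over $\bar{\mathcal E}$ would split over $H$. By (2) we have $i\ne j$. The splitting is then unique, hence $G_F$-equivariant, a contradiction.

ii) Let $P$ be the kernel of $\bar\rho$ on $H$, and $I$ the augmentation ideal of $k[P]$. The span of the regular elements is a left $k[P]$-module, and $IA$ is a nilpotent ideal. So we may replace $A$ by $A/IA$. This algebra is semisimple by Lemma 1 iii), hence a quotient of $\mathfrak l$, and Lemma 1 ii) applies. q.e.d.

**Lemma 3.** *Let $\phi:G_F\to A^\times$ be a continuous homomorphism whose restriction to $H$ is as in Lemma 2 ii). Let $\Psi:G_F\to A^\vee(1)$ be a cocycle such that $\langle\Psi(h),\phi(h)\rangle=0$ for all regular $h$. Then $\Psi$ is a coboundary.*

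*Proof.* The formula $\partial(h)=\Psi(h)\phi(h)$ defines a derivation of $k[H]$ into the bimodule $A^\vee$. Apply Lemma 2 ii) to the image of $(\phi,\partial)$ in the square-zero extension $A\oplus A^\vee$. We get $\langle\partial x,1\rangle=0$ for all $x\in k[H]$. Therefore
$$0=\langle\partial(xy),1\rangle=\langle\partial x,\phi(y)\rangle+\langle\partial y,\phi(x)\rangle .$$
It follows that $\partial$ vanishes on the kernel of $\phi$, so it comes from a derivation $\bar\partial$ of $A$.

The function $g\mapsto\bar\partial(\phi(g))\phi(g)^{-1}$ extends $\Psi|_H$ to a cocycle of $G_F$ with values in the *untwisted* module $A^\vee$. The class of $\Psi|_H$ is thus $G_F$-invariant both in $H^1(H,A^\vee)$ and in $H^1(H,A^\vee)(1)$. Hence it is zero.

So $\Psi$ comes from $H^1(G_F/H,(A^\vee)^H(1))$. Since $H$ spans $A$, the group $G_F/H=\mathbb Z_p^\times$ acts on these coefficients by the nontrivial character $\bar\varepsilon$. This cohomology group therefore vanishes. q.e.d.

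**2.2.** Until the end of Section 3 we fix an integer $r\ge1$ and a decomposition $\mathfrak g=\mathfrak g'\oplus\mathfrak g''$ into sums of isotypic components for $G$, with $\mathfrak g'\ne0$. For any $G$-module $X$, let $d(X)$ be the dimension of the kernel of
$$H^1(G,X)\to\prod_{v\in S}H^1(G_v,X).$$
We make two assumptions.

(a) *Every irreducible $X\subset\mathfrak g'$ satisfies $d(X)\ge36r+36^3$.*

(b) *The module $\mathfrak l'=\mathfrak l\cap\mathfrak g'$ has no $G_F$-constituent of dimension one.*

Call a function $H\to X$ *special* if it has the form $h\mapsto B(\sigma(h),\sigma(h)^{-1})$ with $B$ bilinear. For $X\subset\mathfrak g'$, the special functions form a space of dimension at most $36^3$ which contains the coboundaries. By (b) we have $X^H=0$, so restriction from $G$ to $H$ is injective on $H^1$.

Multiplicities in $\mathfrak g$ are at most $36$. By (a) we can therefore choose a cocycle
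$$\beta=(\beta_1,\dots,\beta_r):G\to\mathfrak g'^{\,r},$$
locally trivial at $S$, whose components in each irreducible $X$ are linearly independent modulo special functions. In other words:
$$\lambda\circ\beta|_H\ \text{ is not special, for any nonzero $G$-map }\lambda:\mathfrak g'^{\,r}\to X. \tag{3}$$
In particular $\lambda\circ\beta$ is not a coboundary, and the $\beta_j$ are independent in $H^1(G,\mathfrak g)$.

Let $\mathcal N=\bar{\mathcal E}\oplus\mathfrak g^r$ be the square-zero extension of $\bar{\mathcal E}$ by the bimodule $\mathfrak g^r$, and put $\sigma'=(1+\beta)\sigma:G_F\to\mathcal N^\times$. We twist the action of $G$ on $\mathcal N$ by the cocycle $1+\beta$. This gives an exact sequence of $G$-modules
$$0\to\mathfrak g^r\to\mathcal N\to\bar{\mathcal E}\to0. \tag{4}$$

When $h$ is regular, let $\mathfrak t(h)\subset\bar{\mathcal E}$ be the span of the six spectral idempotents of $\sigma(h)$. We identify it with its image in $\mathfrak l$. Let $\mathfrak t'(h)\subset\mathcal N$ be the span of the spectral idempotents of $\sigma'(h)$. The spaces fixed by $h$ in $\mathfrak g$, $\bar{\mathcal E}$ and $\mathcal N$ are respectively $\mathfrak t(h)$, $\mathfrak t(h)$ and $\mathfrak t'(h)\oplus\mathfrak t(h)^r$. In each case $h-1$ is invertible on a complement.

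**Proposition 2.**

i) *If $\Psi\in H^1(G,\bar{\mathcal E}^\vee(1))$ and $\Psi(h)$ annihilates $\mathfrak t(h)$ for all regular $h$, then $\Psi=0$.*

ii) *Let $\Psi\in H^1(G,\mathcal N^\vee(1))$ be such that $\Psi(h)$ annihilates $\mathfrak t'(h)$ for all regular $h$. If the image of $\Psi$ in $H^1(G,\mathfrak g''^\vee(1))^r$ is zero, so is its image in $H^1(G,\mathfrak g'^\vee(1))^r$.*

*Proof.* Restriction from $G$ to $G_F$ is injective on cohomology. Since $\sigma(h)\in\mathfrak t(h)$, i) follows from Lemma 3. We prove ii) in three steps.

*Step 1.* Let $\mathcal N_0$ be the span of $\sigma'(H)$. It maps onto $\bar{\mathcal E}$, and $J=\mathcal N_0\cap\mathfrak g^r$ is a $G$-stable sub-bimodule. Modulo $J$, the element $\beta(h)\bar\rho(h)$ is a linear function of $\sigma(h)$. So $\lambda\circ\beta|_H$ is special whenever $\lambda$ kills $J$, and (3) shows that $J\supset\mathfrak g'^{\,r}$. Consequently $\mathcal N_0=\bar{\mathcal E}\oplus J$, and this algebra contains $\sigma'(G_F)$.

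*Step 2.* Let $\phi$ be either $\sigma'$ or its reduction modulo the ideal $\mathfrak l^r$, and put $H_\phi=H\cap\ker\phi$. Let $Y$ be an irreducible $G_F$-constituent of $\mathfrak l(1)$ in the first case, and of $\mathfrak l'$ in the second. We claim that
$$H^1(G_F,Y)\to\mathrm{Hom}(H_\phi,Y)\quad\text{is injective.} \tag{5}$$

First, no conjugate of $Y$ under $\mathrm{Aut}(k)$ occurs in the radical of the target algebra of $\phi$. It does not occur in $\mathfrak n$, because $z$ acts trivially on $Y$. In the first case it does not occur in $\mathfrak l$ either, by Lemma 1 iv). The kernel of $\phi(H)\to\bar\rho(H)$ lies in $1$ plus this radical, so it has no nonzero $G_F$-equivariant homomorphism to $Y$.

Next, $H^1(\bar\rho(H),Y)=0$ by Lemma 1 iii). Lastly, $Y^H$ is either zero or $k(1)$, so $H^1(G_F/H,Y^H)=0$. Now (5) follows by inflation and restriction.

*Step 3.* Take $\phi=\sigma'\bmod\mathfrak l^r$. The span of $\beta(H_\phi)$ is a $G$-submodule of $\mathfrak l'^{\,r}$, and by (3) and (5) it is all of $\mathfrak l'^{\,r}$. Conjugation by $\gamma\in H_\phi$ sends a spectral idempotent $e$ of $\sigma'(h)$ to $e+[\beta(\gamma),e]$. By Lemma 1 ii), the space $\sum_h\mathfrak t'(h)$ therefore contains $[\mathfrak l',\mathfrak l]^r$.

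We have $[\mathfrak l',\mathfrak l]\supset\mathfrak l'$. Indeed, by (b), each nonzero projection of $\mathfrak l'$ to a factor of $\mathfrak l$ is a subspace of $\mathfrak{sl}_2$ of dimension at least two, and its centralizer consists of scalars. So the centralizer of $\mathfrak l'$, which is the orthogonal of $[\mathfrak l',\mathfrak l]$ for the trace form, is orthogonal to $\mathfrak l'$.

Now let $\gamma\in H_{\sigma'}$. The hypothesis, applied to $h$ and to $\gamma h$, shows that $\Psi(\gamma)$ annihilates every $\mathfrak t'(h)$, and hence $\mathfrak l'^{\,r}$. By (5), the image of $\Psi$ in $H^1(G,\mathfrak l'^\vee(1))^r$ is zero. Together with the assumption on $\mathfrak g''$, this lets us choose a cocycle $\Psi$ all of whose values annihilate $\mathfrak l^r$.

For regular $h$ we have $\sigma'(h)\in\mathfrak t'(h)\oplus\mathfrak l^r$, so $\langle\Psi(h),\sigma'(h)\rangle=0$. By Lemma 3, the image of $\Psi$ in $H^1(G,\mathcal N_0^\vee(1))$ vanishes. Since $\mathcal N_0\supset\mathfrak g'^{\,r}$, this proves ii). q.e.d.

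**2.3.** The cohomology groups in Proposition 2 are finite. So its hypotheses need only be tested on finitely many regular elements $h_1,\dots,h_m$. Fix a finite quotient of $G$ through which $\sigma'$ and all the modules and cocycles above factor.

For each $n\ge2$, Chebotarev's theorem gives a set $Q_n$ of $m$ places of $F^+$ outside $S$, split in $F$ and of norm $1$ modulo $p^n$, whose Frobenius elements in this quotient are $h_1,\dots,h_m$. Let $G_n$ be the analogue of $G$ for $S\cup Q_n$.

Let $X$ be a finite $\mathcal O[G_n]$-module. For each $q\in Q_n$, choose submodules $W_q^0\subset X^{G_q}$ and $W_q^1\subset Z^1(G_q,X)$, and view them as a complex $W_q$ with zero differential. We use the Selmer complex [N]
$$K(X)=\mathrm{Cone}\Big(C^\bullet(G_n,X)\oplus\bigoplus_{q\in Q_n}W_q\to\bigoplus_{v\in S\cup Q_n}C^\bullet(G_v,X)\Big)[-1].$$
Its cohomology lies in degrees $1,2,3$. By Poitou–Tate duality, $H^3K(X)$ is dual to $H^0(G_n,X^\vee(1))$, and $H^2K(X)$ is dual to the group of classes in $H^1(G_n,X^\vee(1))$ orthogonal to all the $W_q^1$.

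For the modules in (4) we take $W_q^0=X^{G_q}$. Writing $\mathfrak t=\mathfrak t(h_i)$ and $\mathfrak t'=\mathfrak t'(h_i)$ at the $i$-th place, we take
$$\begin{aligned}
W_q^1(\mathfrak g)&=\mathrm{Hom}(G_q/I_q,\mathfrak t),\\
W_q^1(\bar{\mathcal E})&=\mathrm{Hom}(G_q,\mathfrak t),\\
W_q^1(\mathcal N)&=\mathrm{Hom}(G_q,\mathfrak t')\oplus\mathrm{Hom}(G_q/I_q,\mathfrak t)^r .
\end{aligned}$$
Note that $W_q^1(\mathfrak g)$ is the unramified cohomology and that $W_q^1(\bar{\mathcal E})=H^1(G_q,\bar{\mathcal E})$. With these choices, (4) induces an exact sequence of Selmer complexes. Put
$$b=\dim H^1(G,\mathfrak g''^\vee(1)).$$

**Proposition 3.**

i) *$H^2K(\bar{\mathcal E})=0$ and $\dim H^1K(\bar{\mathcal E})\le6m-30$.*

ii) *$H^3K(\mathfrak g)=0$ and $H^2K(\mathfrak g)=B'\oplus B''$, where $B'$ is dual to $H^1(G,\mathfrak g'^\vee(1))$ and $\dim B''=b$.*

iii) *The connecting map $H^1K(\bar{\mathcal E})\to H^2K(\mathfrak g)^r$, followed by the projection to $B'^{\,r}$, is surjective.*

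*Proof.* In all three cases $W_q^1$ contains the unramified classes, so a class orthogonal to all the $W_q^1$ comes from $G$. For $\mathfrak g$ there is no further condition. Since $G_F$ acts trivially on $\mathfrak g^H$, we get ii).

For $\bar{\mathcal E}$ and $\mathcal N$, the remaining conditions say that $\Psi(h_i)$ annihilates $\mathfrak t(h_i)$, respectively $\mathfrak t'(h_i)$. So $H^2K(\bar{\mathcal E})=0$ by Proposition 2 i). The Euler characteristic of $K(\bar{\mathcal E})$ is $30-6m$: each real place contributes $15$, and each $q$ contributes $6-12$. This proves i).

A linear form on $B'^{\,r}$ which kills the image of the connecting map, extended by zero on $B''^{\,r}$, comes from a linear form on $H^2K(\mathcal N)$. It is zero by Proposition 2 ii). q.e.d.

## 3. Deformations

**3.1.** Put $s=6m$, $\mathcal D=\mathcal O[[z_1,\dots,z_s]]$ and $\mathcal D_n=\mathcal D/\mathfrak m_{\mathcal D}^n$. Let $A$ be a quotient of $\mathcal D_n$. A nonabelian cocycle
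$$u:G_n\to1+\mathcal E\otimes\mathfrak m_A$$
defines a polarized deformation $u\rho_0$, with values in $(\mathcal E\otimes A)^\times$. We call $u$ *admissible* if the following conditions hold up to conjugation by $1+\mathcal E\otimes\mathfrak m_A$ at each place.

- For $v\in S$, the restriction of $u\rho_0$ to $G_v$ is that of $\rho_0$.
- For $q\in Q_n$, its restriction to $G_q$ is $\sum_a\chi_ae_a$, where the $\chi_a$ are characters and the $e_a$ are the spectral idempotents of $\rho_0(\mathrm{Frob}_q)$.

These local representations lift along any surjection $A'\to A$ of such rings with kernel of length one. At $q$ this is because $1+\mathfrak m_{A'}$ is killed by $p^n$. The local lifts at $q$ can be modified by any element of $W_q^1(\bar{\mathcal E})$. So the obstruction to an admissible global lift lies in $H^2K(\bar{\mathcal E})$, which is zero.

Let $\nu_1,\dots,\nu_s$ be cocycles coming from generators of $H^1K(\bar{\mathcal E})$. Then $1+\sum z_i\nu_i$ is admissible over $\mathcal D_n/(\varpi z_i,z_iz_j)$. We lift it to an admissible cocycle $u_n$ over $\mathcal D_n$. From now on we assume $r>b$.

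**Proposition 4.** *There are an $\mathcal O$-algebra map $y_n:\mathcal D_n\to\mathcal O/\varpi^n$ and $r-b$ cocycles $G_n\to\mathcal M/\varpi^n$, for the action twisted by $y_n(u_n)$, with the following properties.*

i) *They are coboundaries on $G_v$ for $v\in S$.*

ii) *For $q\in Q_n$, they are cohomologous on $G_q$ to unramified homomorphisms into the span of the spectral idempotents of Frobenius.*

iii) *Their reductions are linearly independent in $H^1(G_n,\mathfrak g)$.*

*Proof.* Twist $\mathcal M\otimes\mathcal D_n$ by $u_n$. Form its Selmer complex, taking for $W_q^0$ the span of the spectral idempotents of Frobenius and $W_q^1=\mathrm{Hom}(G_q/I_q,W_q^0)$. This is a complex of flat $\mathcal D_n$-modules which commutes with base change and reduces to $K(\mathfrak g)$. By Proposition 3 ii), it is homotopy equivalent to a complex of finite free modules
$$\Theta:P^1\to P^2,\qquad\Theta\equiv0\pmod{\mathfrak m_{\mathcal D}} .$$
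The $\beta_j$ lift to independent classes in $H^1K(\mathfrak g)$. Choose a basis of $P^1$ whose first $r$ vectors reduce to these classes, and a basis of $P^2$ adapted to $B'\oplus B''$.

The coefficient of $z_i$ in the $j$-th column of $\Theta$, taken modulo $\varpi$, is the obstruction to extending $\beta_j$ along the first-order deformation $\nu_i$. Up to a fixed sign, this is also the $j$-th component of the image of $\nu_i$ under the connecting map of (4). Indeed, both classes are the obstruction to lifting $(1+\eta\nu_i+\xi\beta_j)\bar\rho$ from $k[\eta,\xi]/(\eta,\xi)^2$ to $k[\eta,\xi]/(\eta^2,\xi^2)$ under the same local conditions. Namely, the lift must be conjugate to $\bar\rho$ at $S$, and at $Q_n$ it must be a sum of characters whose values on inertia lie in $k[\eta]$.

Consider the entries of $\Theta$ in the first $r$ columns and in the rows of $B'$. By Proposition 3 iii), their linear parts in the $z_i$ are independent modulo $\varpi$. By Hensel's lemma they have a common zero $y_n$, with $y_n(z_i)\in(\varpi)$.

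At $y_n$ the first $r$ columns have at most $b$ nonzero rows. By the theory of elementary divisors, their kernel contains a free direct summand of rank $r-b$. A basis of this summand gives the required cocycles. q.e.d.

**3.2.** We now pass to the limit. Let $\Gamma_n$ be the largest quotient of $G_n$ in which the subgroup fixing $F(\bar\rho,\mu_p)$ becomes pro-$p$. All the above representations and cocycles factor through $\Gamma_n$. Since $\operatorname{card}Q_n=m$, class field theory bounds the number of generators of $\Gamma_n$ independently of $n$. Write all the $\Gamma_n$ as quotients of one free profinite group $\Phi$ of finite rank.

Fix a nonprincipal ultrafilter on the integers; "almost all" will refer to it. Let $\Gamma$ be the inverse limit of those finite quotients of $\Phi$ which factor through almost all $\Gamma_n$. There are only finitely many continuous homomorphisms from $\Phi$ to a given finite group. So any sequence of homomorphisms from the $\Gamma_n$ to that group has a limit on $\Gamma$.

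Taking limits, we get a subgroup $\Gamma_F$ of index two, an element $c$, and maps $G_v\to\Gamma_F$ for $v\in S$. We also get commuting pairs $(\varphi_i,\iota_i)$, $1\le i\le m$, from Frobenius lifts and generators of tame inertia at $Q_n$. The $u_n$ give a cocycle $u$ over $\mathcal D$, and the $y_n$ give a point $y:\mathcal D\to\mathcal O$. Let $y_0$ be the point $z_i=0$. The specializations of $u\rho_0$ at $y_0$ and $y$ are $\rho_0$ and a representation $\rho_y$. Both are absolutely irreducible, since they are conjugate on $G_v$ for $v\mid p$.

For $v\mid p$, let $\mathfrak a_v\subset\mathcal O[[G_v]]$ be the common annihilator of the lattices in all representations which are semistable over $F'_v$ with weights in $[-5,5]$. Let $R$ be the universal ring for continuous six-dimensional pseudocharacters $\tau$ of $\Gamma_F$ which lift $\operatorname{tr}\bar\rho$ and satisfy
$$\tau(cgc)=\varepsilon(g)^{-5}\tau(g^{-1}),\qquad\tau(xg)=0\quad(x\in\mathfrak a_v,\ v\mid p).$$
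It is a complete local Noetherian ring ([Ch], §3). The trace of $u\rho_0$ gives a map $R\to\mathcal D$, so we can view $y_0$ and $y$ as points of $\operatorname{Spec}R[1/p]$.

**Lemma 4.** *The local rings $R_{y_0}$ and $R_y$ have embedding dimension at most $s$.*

*Proof.* Let $\rho$ be $\rho_0$ or $\rho_y$. Since $\rho$ is absolutely irreducible, deformations of $\rho$ and of its trace to $\Omega[\xi]/(\xi^2)$ are the same thing. The polarization condition thus embeds the tangent space in $H^1(\Gamma,\operatorname{ad}\rho)$.

For $v\mid p$, the deformation given by a tangent vector is killed by $\mathfrak a_v$. By compactness, every finite quotient of a lattice in it is then a subquotient of one of the lattices defining $\mathfrak a_v$. The main theorem of [Li] says that such a representation is semistable over $F'_v$. So the local class lies in $H^1_g(G_v,\operatorname{ad}\rho)$.

By purity and the local Euler characteristic formulas (see [A], §1), this space has dimension $h^0(G_v,\operatorname{ad}\rho)+15[F_v^+:\mathbb Q_p]$. For the other $v\in S$, the whole of $H^1(G_v,\operatorname{ad}\rho)$ has dimension $h^0(G_v,\operatorname{ad}\rho)$. The image of the tangent space under restriction to $S$ therefore has dimension at most
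$$30+\sum_{v\in S}h^0(G_v,\operatorname{ad}\rho).$$

Let $Z(X)$ be the group of cocycles $\Gamma\to X$ equipped with trivializations on the $G_v$, $v\in S$, modulo those coming from elements of $X$. Let $\Gamma$ act on $\mathcal E$ through $\operatorname{ad}\rho$. Its reduction is the module $\bar{\mathcal E}$ of Section 2, and for almost all $n$ there are injections
$$Z(\mathcal E)/\varpi\hookrightarrow Z(\bar{\mathcal E})\hookrightarrow H^1K(\bar{\mathcal E}).$$
So $Z(\mathcal E)$ has rank at most $s-30$. Since $H^0(\Gamma,\operatorname{ad}\rho)=0$, the kernel of restriction to $S$ has dimension at most $s-30-\sum_{v\in S}h^0(G_v,\operatorname{ad}\rho)$. Adding the two bounds gives $s$. q.e.d.

**3.3.** The characteristic polynomial of $\varphi_i$ splits over $R$, with six residually distinct roots. Let $e_{i,a}\in R[\varphi_i]$ be the corresponding Lagrange polynomials. The $s$ elements $\tau(\iota_ie_{i,a})\in1+\mathfrak m_R$ define a map
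$$\Lambda=\mathcal O[[\mathbb Z_p^s]]\to R .$$

**Proposition 5.** *There is an $R$-module $M_\infty$, free of rank at most $D$ over $\Lambda$, whose support contains $y_0$.*

*Proof.* This is the Taylor–Wiles construction (compare [N-T], §4). Let $T_n$ be the maximal $p$-quotient of the product of the diagonal tori over the residue fields at $Q_n$. The chosen generators of inertia make it a quotient of $\mathbb Z_p^s$. At $Q_n$, replace $U$ by the kernel of the map from the product of the Iwahori subgroups to $T_n$. Localize the resulting module of forms at $\mathfrak m$, and at the maximal ideals of the Hecke algebras of the diagonal tori given by our ordering of the eigenvalues of Frobenius. Call this direct summand $M_n$. It is free over $\mathcal O[T_n]$, since all stabilizers have order prime to $p$.

Suppose that $\pi$ contributes to $M_n$, and let $q\in Q_n$. Then $\pi_q$ is a constituent of a tame principal series. This principal series is irreducible, because the eigenvalues of Frobenius are distinct modulo $\varpi$ while the norm of $q$ is $1$ modulo $p$. The localization selects one line in its Jacquet module, and the factor of $T_n$ at $q$ acts trivially on this line exactly when $\pi_q$ is unramified. So the $T_n$-coinvariants of $M_n$ have the same rank and the same eigensystems as $M(U)_{\mathfrak m}$.

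The traces of the $\rho_\pi$ form a pseudocharacter $\tau_n$. It takes values in the Hecke algebra of $M_n$, by Chebotarev's theorem. It satisfies the conditions defining $R$, by 1.3. By (A), the elements $\tau_n(\iota_ie_{i,a})$ act as the corresponding generators of $T_n$.

Choose bases of the $M_n$. For any open ideal $\mathfrak b\subset\Lambda$ and large $n$, the module $M_n/\mathfrak b$ is then a fixed free $\Lambda/\mathfrak b$-module. Only finitely many actions of pseudocharacters on it can occur, because $\Phi$ is finitely generated. Taking the limit along the ultrafilter, and then over $\mathfrak b$, gives $M_\infty$. Each $M_n$ has a quotient $\mathcal O$ on which $\tau_n$ acts by $\operatorname{tr}\rho_0$, so the same is true of $M_\infty$. q.e.d.

**3.4. Theorem 1.** *Under the assumptions* (a) *and* (b) *of* 2.2,
$$r\le b+4+\log_2D .$$

*Proof.* We may assume $r>b$. Let $x$ be $y_0$ or $y$, and suppose that $x$ lies in the support of $M_\infty$. Since $M_\infty$ is free over $\Lambda$, the module $M_{\infty,x}$ has depth at least $s$. By Lemma 4, $R_x$ is regular of dimension $s$. By the Auslander–Buchsbaum formula, $M_{\infty,x}$ is free over $R_x$.

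This applies to $y_0$. Hence every prime of $R$ contained in $\ker y_0$ lies in the support of $M_\infty$. One such prime is the kernel of $R\to\mathcal D$, and it is contained in $\ker y$. So $y$ lies in the support too. Thus $R_y$ is regular of dimension $s$, and $M_{\infty,y}$ is a nonzero free $R_y$-module.

Let $\mathfrak p$ be the prime of $\Lambda$ below $y$; it is generated by $s$ elements. The ring $A=R_y/\mathfrak pR_y$ is a direct summand, as a module, of $(M_\infty/\mathfrak p)[1/p]$. So it is an Artinian complete intersection of length at most $D$. If $e$ is its embedding dimension, $A$ is the quotient of a regular local ring of dimension $e$ by $e$ elements in the square of the maximal ideal. Therefore
$$2^e\le\operatorname{length}A\le D. \tag{6}$$

It remains to bound $e$ from below. The limits of the cocycles of Proposition 4 are $r-b$ cocycles $\Gamma\to\mathcal M$ for $\operatorname{ad}\rho_y$, whose reductions are independent in $H^1(\Gamma,\mathfrak g)$. The torsion of $H^1(\Gamma,\mathcal M)$ is generated by at most $\dim\mathfrak g^\Gamma\le4$ elements. So these cocycles span a subspace of $H^1(\Gamma,\operatorname{ad}\rho_y)$ of dimension at least $r-b-4$.

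By Proposition 4 i), the corresponding deformations are constant on the $G_v$, $v\in S$, so they define tangent vectors to $R_y$. By Proposition 4 ii), they leave the elements $\tau(\iota_ie_{i,a})$ constant, so they are tangent to $A$. Hence $e\ge r-b-4$, and the theorem follows from (6). q.e.d.

## 4. Selmer groups

**4.1.** Write $H^i(\mathbb Z[1/Np],-)$ for the cohomology of the Galois group of the maximal extension of $\mathbb Q$ unramified outside $Np\infty$.

Let $L$ be a number field of bounded degree and $\Sigma$ a finite set of its places. Class field theory and Minkowski's bound for the class number give, uniformly in $p$,
$$\dim\mathrm{Hom}(G_{L,\Sigma},\mathbb F_p)\ll1+\operatorname{card}\Sigma+\log|\mathrm{disc}\,L| . \tag{7}$$

**Theorem 2.** *Let $f$ be a newform of weight $w\ge2$, level $N$ and trivial character. Let $p>163$, and let $V$ be any Tate twist of a mod $p$ representation of $f$ satisfying $(*)$. Then*
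$$\dim H^i(\mathbb Z[1/Np],V)\ll\log(wNp),\qquad i=1,2.$$

*Proof.* We can find a number $T$, with $36^3\le T\ll\mathcal L$ and $\log_2D\le T$, such that every irreducible $X\subset\mathfrak g$ has the following two properties.

- Both $\dim H^1(G,X)$ and $\dim H^1(G,X^\vee(1))$ are at most $d(X)+T$. This follows from (1), the local Euler characteristic formula and Poitou–Tate duality.
- If $X\subset\mathfrak l$ has a one-dimensional $G_F$-constituent, then $d(X)\le T$. Indeed, $X|_{G_F}$ is then a sum of at most two characters of order at most two, unramified outside $S$. We apply (7) to the field they cut out.

There are at most $36$ values of $d(X)$. So, for some $T'=10^{4i}T$ with $0\le i\le36$, none of them lies in the interval $(T',10^4T']$. Let $\mathfrak g'$ be the sum of the isotypic components with $d(X)>10^4T'$, and let $r=\lceil100T'\rceil$.

Assumptions (a) and (b) hold, and $b\le72T'$. If $\mathfrak g'$ were nonzero, Theorem 1 would give $100T'\le73T'+4$, which is false. So $\mathfrak g'=0$, and
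$$\dim H^1(G,\mathfrak g)\ll\mathcal L .$$

The element $c$ exchanges the summands $\mathrm{Hom}(V_1,V_2)\simeq V$ and $\mathrm{Hom}(V_3,V_4)$ of $\mathfrak g$. By Shapiro's lemma, $H^1(G_F,V)$ is a direct summand of $H^1(G,\mathfrak g)$. Since $[F:\mathbb Q]=4$, the group $H^1(\mathbb Z[1/Np],V)$ injects into $H^1(G_F,V)$. This settles the case $i=1$, and the global Euler characteristic formula gives the case $i=2$. q.e.d.

**4.2. Theorem 3.** *There is an absolute constant $C$ such that, for every elliptic curve $E$ over $\mathbb Q$ of conductor $N$ and every prime $p$,*
$$\operatorname{rank}E(\mathbb Q)+\dim\text{Ш}(E)[p]\ \le\ \dim\mathrm{Sel}_p(E)\ \le\ C\log(Np).$$
*In particular $t_p\le C\log(Np)$.*

*Proof.* The first inequality is the descent sequence, and $t_p\le\dim\text{Ш}(E)[p]$. The group $\mathrm{Sel}_p(E)$ is contained in $H^1(\mathbb Z[1/Np],E[p])$. When $p\le163$ it is enough to apply (7) to $\mathbb Q(E[p])$.

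Let $p>163$. Since $E$ is modular, we only have to check $(*)$. By [Ma], $E[p]$ is irreducible. Being odd, it is absolutely irreducible. If the image of Galois has order divisible by $p$, it contains $SL_2(\mathbb F_p)$ ([Se], §2), and $(*)$ holds.

Suppose that the image has order prime to $p$. The curve becomes semistable over an extension of $\mathbb Q_p$ of ramification index at most $6$. In the ordinary and multiplicative cases, the two characters of inertia of this extension have ratio $\bar\varepsilon$. In the supersingular case, the Newton polygon of multiplication by $p$ has a single slope, as two slopes would force wild ramification. Inertia then acts through a fundamental character of level two, raised to the ramification index (see [Se], §1). In all cases the projective image of inertia at $p$ is cyclic, of order at least $(p-1)/6>5$.

The projective image of Galois is therefore dihedral, and inertia at $p$ lies in its cyclic subgroup of index two. The corresponding quadratic field is unramified at $p$, so it is not contained in $\mathbb Q(\mu_p)$. The projective image of $H_V$ thus contains a reflection, as well as the commutator subgroup, which is cyclic of order greater than two. This proves $(*)$, and Theorem 2 applies. q.e.d.

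**4.3.** Theorem 3 gives $\dim\mathrm{Sel}_p(E)\le C(A+1)\log N$ for all $p\le N^A$. It does not give a bound independent of $p$ for a fixed curve, as the finiteness of $\text{Ш}(E)$ would. The term $\log p$ enters through the discriminant of $F$ and the level of the forms in Proposition 1, and we do not know how to remove it.
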